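\documentclass[a4paper,reqno,10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Empty}[Theorem]{}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\spt}{spt}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{On the prescribed Jacobian equation with rough data of arbitrary sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that every bounded measurable function on $\R^d$, whatever
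  its sign, is the Jacobian of a map that is locally Lipschitz up to a
  power of the logarithm. The first $d-1$ components of the map can be
  taken of class $C^1$. More generally, every distribution of H\"older
  regularity $\gamma - 1$, with $0 < \gamma \leq 1$, is a single
  product $\diff u_1 \wedge \cdots \wedge \diff u_{d-1} \wedge \diff
  v$, where the $u_i$ are $C^1$ and $v$ is $\gamma$-H\"older up to a
  power of the logarithm. Such a loss cannot be avoided. The
  construction rests on the Beck--Fiala theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The prescribed Jacobian equation
\begin{equation}
  \label{eq:jac}
  \diff u_1 \wedge \cdots \wedge \diff u_d = f, \qquad d \geq 2,
\end{equation}
is well understood when $f$ is positive and H\"older continuous: by a
theorem of B.~Dacorogna and J.~Moser \cite{DM}, it has a solution with
one more derivative than $f$. For a density that is only bounded above
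and away from zero, T.~Rivi\`ere and D.~Ye \cite{RY} and C.~McMullen
\cite{McM} constructed H\"older solutions. Their exponent depends on
the oscillation of $f$, and it can be taken arbitrarily close to $1$
if $f$ is continuous \cite{RY}. The sign condition was removed for
smooth data by G.~Cupini, B.~Dacorogna and O.~Kneuss \cite{CDK}.

This article deals with data that are both rough and of arbitrary
sign. The question is how much of the expected gain of one derivative
survives. R.~Coifman, P.-L.~Lions, Y.~Meyer and S.~Semmes \cite{CLMS}
asked whether every function in the Hardy space is the Jacobian of a
map in $\dot W^{1,d}$, and T.~Iwaniec \cite{Iwa} extended the question
to $L^p$. The original question has recently been answered in the
negative \cite{Hardy}. For bounded data, the full gain fails as well:
there may be no bi-Lipschitz solution \cite{BK, McM}, and indeed no
Lipschitz one \cite{Tak}. Much less is known about existence. As
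A.~Guerra, L.~Koch and S.~Lindberg observe in
\cite[Section~1.2]{GKL}, there has been no systematic way of building
solutions for a general discontinuous $f$.

The difficulty is that the linearization of \eqref{eq:jac} degenerates
where $f$ vanishes. One can always put $u_i = x_i$ for $i < d$ and
obtain $u_d$ by integrating $f$ along vertical lines, but this gains
nothing in the horizontal directions. Integration along random curves
does have a regularizing effect, as in the work of A.~Davie \cite{Dav}
and of R.~Catellier and M.~Gubinelli \cite{CG}. There, however, a gain
of almost one derivative requires curves as rough as Brownian paths,
and the $u_i$ inherit this roughness.

We show that the whole derivative can be recovered, up to a power of
the logarithm. For every $f \in L^\infty(\R^d)$, equation
\eqref{eq:jac} has a distributional solution in which $u_1, \dots,
u_{d-1}$ are $C^1$-small perturbations of the coordinates and $u_d$
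has the local modulus of continuity
\[
h \left( \log \frac{e}{h} \right)^{6d+7}.
\]
In particular, the solution is locally $\alpha$-H\"older for all
$\alpha < 1$. The same holds, with $h^\gamma$ in place of the first
factor, for every distribution of regularity $\gamma - 1$, where $0 <
\gamma < 1$. The result is optimal except for the power of the
logarithm. For $\gamma < 1$ we prove this below. For $\gamma = 1$ and
positive data our solution is a homeomorphism, and M.~Dymond and
V.~Kalu\v{z}a \cite{DK} have shown that a small power is then
impossible.

The curves along which we integrate are chosen in terms of $f$. We
start from a random foliation that is perturbed independently in each
dyadic cube. The integral of $f$ along its leaves is a telescopic sum
of conditional expectations, one for each scale, and each difference
is a sum of local contributions with random signs. A leaf meets about
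$2^k$ cubes of side $2^{-k}$, so independent signs would cost a factor
$2^{k/2}$. The theorem of J.~Beck and T.~Fiala \cite{BF} provides
signs for which this factor is only a power of $k$, on all leaves at
once. Fixing random variables one after another while controlling a
conditional expectation is an idea of P.~Erd\H{o}s and J.~Selfridge
\cite{ES}. The reduction of partial sums to dyadic intervals follows
\cite{Beck}.

Section~\ref{sec:prelim} describes the data and the meaning of
\eqref{eq:jac}, and Section~\ref{sec:lower} contains the lower bound.
Sections~\ref{sec:balance} and~\ref{sec:random} develop the two tools,
which are combined in Section~\ref{sec:main}.

\section{Preliminaries}
\label{sec:prelim}

\begin{Empty}[Notations]
  We fix $d \geq 2$ and put $n = d-1$. Points of $\R^d$ are written $x
  = (y,s)$, with $y \in \R^n$ and $s \in \R$. After a change of
  variables they are written $(t,s)$. If $\Phi$ takes values in
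  $\R^d$, then $\widehat\Phi$ consists of its first $n$ components.
  The letters $a,b,c$ in derivatives are multi-indices. We set $r_k =
  2^{-k}$ for $k \geq 0$. Constants denoted by $C$ may change at each
  occurrence.
\end{Empty}

\begin{Empty}[Fractional distributions]
  \label{e:frac}
  Let $0 < \gamma \leq 1$. A distribution $f$ on $\R^d$ is
  \emph{$\gamma$-fractional} if there is $M \geq 0$ such that
  \begin{equation}
    \label{eq:frac}
    |\langle f, \psi \rangle| \leq M \|\psi\|_1^\gamma \left(
    \|\psi\|_1 + \|\nabla \psi\|_1 \right)^{1-\gamma} \quad \text{for
      all } \psi \in C_c^\infty(\R^d).
  \end{equation}
  The least such $M$ is denoted $[f]_\gamma$. This is the inequality
  by which Ph.~Bouafia \cite{Bou} defines fractional charges, taken in
  top degree and with a uniform constant. Such an $f$ extends
  continuously to $W^{1,1}(\R^d)$, so it acts on $C^1_c(\R^d)$.

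  The $1$-fractional distributions are the bounded functions. The
  divergence of a $\gamma$-H\"older vector field $X$ is
  $\gamma$-fractional. Indeed, mollifying $X$ at scale $h$ gives
  \[
  |\langle \Div X, \psi \rangle| \leq C h^{\gamma - 1} \|\psi\|_1 + C
  h^\gamma \|\nabla \psi\|_1,
  \]
  and one takes $h = \|\psi\|_1 / \|\nabla \psi\|_1$. We will use
  \eqref{eq:frac} in the following form.
\end{Empty}

\begin{Lemma}
  \label{lem:slab}
  Let $f$ be a bounded function with $[f]_\gamma \leq 1$, and let $J$
  be an interval of length $|J| \leq r \leq 1$. Suppose that $\psi \in
  C^1(\R^d)$ satisfies $|\psi| + r |\nabla \psi| \leq A$, and that the
  functions $\psi(\cdot, s)$, $s \in J$, vanish outside a common ball
  of radius $Rr$. Then
  \[
  \left| \int_{\R^n \times J} f \psi \right| \leq C(d,R) \, A \, r^n
  |J|^\gamma.
  \]
\end{Lemma}

\begin{proof}
  The product of $\psi$ with the indicator function of $\R^n \times J$
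  has $L^1$ norm at most $CAr^n |J|$ and total variation at most
  $CAr^n$. Apply \eqref{eq:frac} to its mollifications and pass to the
  limit.
\end{proof}

\begin{Empty}[Jacobians]
  \label{e:jac}
  Let $u = (u_1, \dots, u_n, v)$, where the $u_i$ are Lipschitz and
  $v$ is continuous. The bounded vector field $B$ defined by $B \cdot
  \xi = \det(\nabla u_1, \dots, \nabla u_n, \xi)$ is divergence free.
  The \emph{Jacobian} $Ju = \diff u_1 \wedge \cdots \wedge \diff u_n
  \wedge \diff v$ is the distribution
  \begin{equation}
    \label{eq:defJ}
    \langle Ju, \psi \rangle = - \int v \, B \cdot \nabla \psi.
  \end{equation}
  It is the pointwise determinant when $v$ is Lipschitz. When $v$ is
  H\"older continuous, one sees by mollifying $v$ that it agrees with
  the Young type product of R.~Z\"ust \cite{Zus}, and with the
  Jacobian of \cite{BN} whenever the exponent exceeds $(d-1)/d$.

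  If $v$ is $\gamma$-H\"older, the argument of
  Paragraph~\ref{e:frac} shows that $Ju$ is $\gamma$-fractional. Thus
  fractional distributions are the natural data for our problem. The
  next lemma reduces that problem to finding a good change of
  variables.
\end{Empty}

\begin{Lemma}
  \label{lem:change}
  Let $\Phi(x) = (\widehat\Phi(x), s)$ be a Lipschitz, orientation
  preserving $C^1$ diffeomorphism of $\R^d$. Let $f$ be
  $\gamma$-fractional and let $V$ be a continuous function such that
  \begin{equation}
    \label{eq:straight}
    - \int V \, \partial_s \zeta = \langle f, \zeta \circ \Phi \rangle
    \quad \text{for all } \zeta \in C_c^\infty(\R^d).
  \end{equation}
  Then $u = (\widehat\Phi, V \circ \Phi)$ satisfies $Ju = f$.
\end{Lemma}

\begin{proof}
  By density, \eqref{eq:straight} holds for $\zeta \in
  C^1_c(\R^d)$. Given a test function $\psi$, put $\zeta = \psi \circ
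  \Phi^{-1}$. Then $B \cdot \nabla \psi = ((\partial_s \zeta) \circ
  \Phi) \det D\Phi$, and it remains to change variables in
  \eqref{eq:defJ}.
\end{proof}

\section{Necessity of a logarithmic loss}
\label{sec:lower}

A bounded vector field is almost constant over long ranges of scales.
A datum that oscillates in every direction within such a range
therefore forces $v$ to be large.

\begin{Proposition}
  \label{prop:lower}
  Let $0 < \gamma < 1$ and $0 \leq p < (1-\gamma)/3$. There is a
  $\gamma$-fractional distribution $f$ with the following property. On
  no nonempty open set does $Ju = f$ have a solution such that $u_1,
  \dots, u_n$ are Lipschitz and $v$ has a modulus of continuity $C
  h^\gamma \log(e/h)^p$.
\end{Proposition}

\begin{proof}
  For each integer $k \geq 1$, let $L$ be the power of $2$ with $L^3
  \leq k < 8L^3$, and put $\xi_k = (\cos(\pi k / L), \sin(\pi k / L),
  0, \dots, 0)$. Define
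  \[
  f = \sum_{k \geq 1} 2^{k(1-\gamma)} \cos(2^k \xi_k \cdot x).
  \]
  This is the divergence of the $\gamma$-H\"older field $\sum_k
  2^{-k\gamma} \sin(2^k \xi_k \cdot x) \xi_k$. Suppose that a solution
  as in the statement exists near a closed dyadic cube $Q_0$. Below,
  $L$ is a large power of $2$ and constants do not depend on it.

  Let $B_j$ be the function obtained by averaging $B$ over the dyadic
  cubes of side $2^{-j}$. The differences $B_{j+3L} - B_j$, for $j =
  L^3 + 3Li$ and $0 \leq i < 2L^2$, are orthogonal in $L^2(Q_0)$.
  Hence one of them has norm at most $C/L$. For this $j$, there is a
  dyadic cube of side $2^{-j}$ in $Q_0$ on which the mean of
  $|B_{j+3L} - \bar B|$ is at most $C/L$, where $\bar B$ is the value
  of $B_j$ on that cube. Choose $k \in [j+L, j+2L)$ with $|\xi_k \cdot
  \bar B| \leq C/L$. Then choose a dyadic subcube $Q$ of side
  $L2^{-k}$ on which the mean of $|B_{j+3L} - \bar B|$ is still at
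  most $C/L$.

  Let $\theta_Q$ be a fixed nonnegative bump function, rescaled so as
  to be supported in $Q$, with integral $|Q|$. We test the equation
  against $\psi = \theta_Q \cos(2^k \xi_k \cdot x)$. An integration by
  parts gives $|\int \theta_Q e^{i \eta \cdot x}| \leq C |Q| 2^k / (L
  |\eta|)$. Moreover, $|2^k \xi_k \pm 2^{k'} \xi_{k'}| \geq \frac12
  \max\{2^k, 2^{k'}\}$ for $k' \neq k$. Summing over $k'$, we obtain
  \begin{equation}
    \label{eq:lower}
    \langle f, \psi \rangle = \left( \tfrac12 + O(L^{-1}) \right)
    2^{k(1-\gamma)} |Q|.
  \end{equation}

  On the other hand, fix $x_Q \in Q$ and put $G = (v - v(x_Q)) \nabla
  \psi$. Since $\Div B = 0$,
  \[
  - \langle f, \psi \rangle = \int \bar B \cdot G + \int (B_{j+3L} -
  \bar B) \cdot G + \int (B - B_{j+3L}) \cdot G.
  \]
  On $Q$ we have $|v - v(x_Q)| \leq C L^{3p} (L2^{-k})^\gamma$,
  $|\nabla \psi| \leq C2^k$ and $|\bar B \cdot \nabla \psi| \leq
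  C2^k/L$. The first two integrals are therefore bounded by $C L^{3p +
    \gamma - 1} 2^{k(1-\gamma)} |Q|$. In the third, $B - B_{j+3L}$ has
  mean zero on each dyadic cube of side $2^{-j-3L} \leq 2^{-k-L}$. The
  oscillation of $G$ on such a cube is at most
  \[
  C L^{3p} \, 2^{k(1-\gamma)} \left( 2^{-\gamma L} + L^\gamma 2^{-L}
  \right),
  \]
  so the third integral obeys the same bound. As $3p + \gamma < 1$,
  this contradicts \eqref{eq:lower} for large $L$.
\end{proof}

\section{Balancing smooth functions}
\label{sec:balance}

We recall the theorem of Beck and Fiala \cite{BF}, with its short
proof.

\begin{Theorem}[Beck--Fiala]
  \label{thm:BF}
  Let $(c_{iq})$ be a real matrix with countably many rows and
  columns. Suppose that each row has finitely many nonzero entries and
  that $\sum_i |c_{iq}| \leq A$ for every $q$. Then there are signs
  $\sigma_q \in \{-1, 1\}$ such that $|\sum_q \sigma_q c_{iq}| \leq
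  2A$ for every $i$.
\end{Theorem}

\begin{proof}
  By compactness of the space of signs, we may assume that the matrix
  is finite. We move a point $\sigma$ of the cube $\prod_q [-1,1]$,
  starting from $0$. Call $q$ free if $|\sigma_q| < 1$, and call the
  row $i$ active if $\sum_{q \text{ free}} |c_{iq}| > A$. As long as
  there are free indices, they outnumber the active rows. We can
  therefore move the free coordinates along a line, keeping $\sum_q
  \sigma_q c_{iq} = 0$ for all active rows, until one more coordinate
  reaches $\pm 1$. After a row has ceased to be active, its sum
  changes by at most $2A$.
\end{proof}

\begin{Proposition}
  \label{prop:balance}
  Let $r, R, A, N > 0$, and let $Y_{q,J} \in C^{2n+3}(\R^n)$ be real
  functions indexed by two countable sets. Suppose that
  \begin{enumerate}
  \item[(A)] each $Y_{q,J}$ is supported in a ball of radius $Rr$;
  \item[(B)] $|\partial^a Y_{q,J}| \leq A r^{-|a|}$ for $|a| \leq
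    2n+3$;
  \item[(C)] for each $q$, at most $N$ of the functions $Y_{q,J}$ are
    nonzero;
  \item[(D)] for each $J$, the supports of the $Y_{q,J}$ form a
    locally finite family.
  \end{enumerate}
  Then there are signs $\sigma_q$ such that, for all $J$ and $|a| \leq
  1$,
  \[
  \Big| \partial^a \sum_q \sigma_q Y_{q,J} \Big| \leq C(n,R) \, N A \,
  r^{-|a|}.
  \]
\end{Proposition}

\begin{proof}
  After rescaling, $r = 1$. Choose $\theta \in C_c^\infty((-1,1)^n)$
  whose integer translates sum to $1$. For $j, \nu \in \Z^n$, let
  $F_{j,\nu}(Y)$ be the $\nu$-th Fourier coefficient of $\theta(\cdot
  - j) Y$ on the cube $j + [-1,1]^n$. By (B),
  \[
  |F_{j,\nu}(Y_{q,J})| \leq CA (1+|\nu|)^{-2n-3}.
  \]
  Consider the matrix that has two rows for each triple $(J,j,\nu)$,
  namely the real and imaginary parts of $(1+|\nu|)^{n+2}
  F_{j,\nu}(Y_{q,J})$. By (D), each row has finitely many nonzero
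  entries. By (A), (C) and the summability of $(1+|\nu|)^{-n-1}$, each
  column has $\ell^1$ norm at most $CNA$. Theorem~\ref{thm:BF} yields
  signs such that
  \[
  \Big| F_{j,\nu} \Big( \sum_q \sigma_q Y_{q,J} \Big) \Big| \leq CNA
  (1+|\nu|)^{-n-2}
  \]
  for all $J, j, \nu$. Summing the Fourier series, we find that
  $\theta(\cdot - j) \sum_q \sigma_q Y_{q,J}$ has $C^1$ norm at most
  $CNA$. Finally we sum over $j$, using the bounded overlap of the
  supports.
\end{proof}

\section{A random diffeomorphism}
\label{sec:random}

The objects of this section do not depend on $f$.

\begin{Empty}[Construction]
  Let $(b_i)_{i \geq 1}$ list the vectors $2^{-j-l} e_m$, where $j, l
  \geq 1$ and $e_1, \dots, e_n$ is the standard basis of $\R^n$, with
  one term for each triple $(j,l,m)$. Then $\sum_i |b_i| = n$. For a
  family of signs $\sigma_{k,q,i}$, indexed by $k \geq 1$, $q \in
  \Z^d$ and $i \geq 1$, we put
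  \[
  \omega_{k,q} = \sum_{i \geq 1} \sigma_{k,q,i} \, b_i \in [-1,1]^n.
  \]
  We call $k$ the \emph{generation} of these signs. Signs that have
  not been fixed are always taken independent and uniformly
  distributed. Each coordinate of $\omega_{k,q}$ is then a sum $\sum_j
  2^{-j} U_j$ of independent variables, with $U_j$ uniform on
  $[-1,1]$. The characteristic function of this classical sum is
  $\prod_j \sin(2^{-j}\xi) / (2^{-j}\xi)$, which decays faster than
  any power. Hence $\omega_{k,q}$ has a density $\rho \in
  C_c^\infty(\R^n)$.

  Fix a nonnegative $\chi \in C_c^\infty((-1,1)^d)$ whose integer
  translates sum to $1$, and put $\chi_{k,q}(x) = \chi(x/r_k - q)$.
  Let $\varepsilon \in (0,1)$ and $\varepsilon_k = \varepsilon
  k^{-2}$. We define
  \[
  \varphi_k(x) = x + \varepsilon_k r_k \sum_{q \in \Z^d} \chi_{k,q}(x)
  \, (\omega_{k,q}, 0), \qquad \Phi_{j,k} = \varphi_j \circ \cdots
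  \circ \varphi_k.
  \]
  An empty composition is the identity, and we abbreviate $\Phi_k =
  \Phi_{1,k}$. All these maps preserve the last coordinate.
\end{Empty}

\begin{Lemma}
  \label{lem:diffeo}
  Let $0 < \delta \leq 1/4$. If $\varepsilon = \varepsilon(d,\delta)$
  is small enough, the following holds for every choice of signs.
  \begin{enumerate}
  \item[(A)] $\Phi_{j,k}$ is a smooth diffeomorphism of $\R^d$, with
    $\|\Phi_{j,k} - \id\|_\infty \leq \delta r_j$ and $\|D\Phi_{j,k} -
    I\|_\infty \leq \delta$.
  \item[(B)] $\|D^m \Phi_{j,k}\|_\infty \leq C(d,m) \, r_k^{1-m}$ for
    all $m \geq 1$.
  \item[(C)] As $k \to \infty$, the maps $\Phi_{j,k}$ converge
    uniformly, together with their first derivatives, to a $C^1$
    diffeomorphism $\Phi_{j,\infty}$ that satisfies the bounds in (A).
  \item[(D)] As the signs vary, the maps $\Phi = \Phi_{1,\infty}$ have
    equicontinuous derivatives.
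  \end{enumerate}
\end{Lemma}

\begin{proof}
  We have $\|D^m(\varphi_k - \id)\|_\infty \leq C(d,m) \varepsilon_k
  r_k^{1-m}$ for all $m \geq 0$.

  (A). The displacement is at most $C \sum_{i \geq j} \varepsilon_i
  r_i$, and $\|D\Phi_{j,k} - I\|_\infty \leq \prod_i (1 +
  C\varepsilon_i) - 1$. Both bounds follow for small $\varepsilon$. A
  $C^1$ map whose differential stays within $1/4$ of $I$ is a
  diffeomorphism of $\R^d$.

  (B). Put $A_{k,m} = r_k^{m-1} \|D^m \Phi_{j,k}\|_\infty$. For $m
  \geq 2$, the chain rule applied to $\Phi_{j,k-1} \circ \varphi_k$
  gives
  \[
  A_{k,m} \leq 2^{1-m} (5/4)^m A_{k-1,m} + C(d,m) \sum_{1 \leq l < m}
  A_{k-1,l}.
  \]
  Since $2^{1-m}(5/4)^m \leq 25/32$, we conclude by induction on $m$.

  (C) and (D). By (B),
  \[
  \|D\Phi_{j,k} - D\Phi_{j,k-1}\|_\infty \leq C \|D^2
  \Phi_{j,k-1}\|_\infty \, \varepsilon_k r_k + C \varepsilon_k \leq C
  \varepsilon_k,
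  \]
  and $\|\Phi_{j,k} - \Phi_{j,k-1}\|_\infty \leq C r_k$. This proves
  (C). It also shows that $D\Phi$ is within $C/k$ of the
  $Cr_k^{-1}$-Lipschitz map $D\Phi_k$, whence (D).
\end{proof}

From now on, $\delta$ and $\varepsilon$ are fixed, and constants may
depend on them. We set
\[
\Lambda_k = (k+1)^{6n+10}.
\]

\begin{Proposition}
  \label{prop:kernel}
  Let $k \geq 0$ and fix the signs of generations at most $k$. For
  each $x \in \R^d$, the random vector $\widehat\Phi(x)$ has a smooth
  density $t \mapsto K_k(x,t)$, with the following properties.
  \begin{enumerate}
  \item[(A)] The functions $\partial_t^a K_k$ are of class $C^1$, and
    \[
    |\partial_x^b \partial_t^a K_k| \leq C \Lambda_k \,
    r_k^{-n-|a|-|b|} \quad \text{for } |a| \leq 2n+3, \ |b| \leq 1.
    \]
    If $k \geq 1$, the same bound holds for the gradient of
    $\partial_x^b \partial_t^a K_k$ with respect to any one of the
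    vectors $\omega_{k,q} \in [-1,1]^n$.
  \item[(B)] If $t \in \R^n$ and $J$ is an interval with $|J| \leq
    r_k$, the functions $y \mapsto K_k((y,s),t)$, $s \in J$, vanish
    outside a common ball of radius $3r_k$. So do their derivatives in
    $t$.
  \item[(C)] If $k \geq 1$, the average of $K_k$ over the signs of
    generation $k$ is $K_{k-1}$.
  \end{enumerate}
\end{Proposition}

\begin{proof}
  Put $\ell = \varepsilon_{k+1} r_{k+1}$. We first consider
  $\widehat\varphi_{k+1}(x)$, and we drop the index $k+1$ from $\chi$
  and $\omega$. At most $2^d$ of the functions $\chi_q$ are nonzero at
  a given point. Thus, near that point, some $\chi_{q_0}$ exceeds
  $2^{-d-1}$. There, $\widehat\varphi_{k+1}(x)$ has the density
  \[
  p(x,z) = \E \left[ \frac{1}{(\ell \chi_{q_0}(x))^n} \, \rho \left(
    \frac{z - y - \ell \sum_{q \neq q_0} \chi_q(x) \omega_q}{\ell
      \chi_{q_0}(x)} \right) \right].
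  \]
  As $\ell \leq r_{k+1}$, the derivatives of order $m$ of $p$ are
  bounded by $C(d,m) \ell^{-n-m}$. By independence,
  $\widehat\Phi_{k+1,\infty}(x)$ has the density
  \[
  P(x,z) = \E \, p(\Phi_{k+2,\infty}(x), z).
  \]
  By Lemma~\ref{lem:diffeo}, $P(x,z) = 0$ for $|z - y| > r_{k+1}$, the
  functions $\partial_z^a P$ are $C^1$, and
  \begin{equation}
    \label{eq:P}
    |\partial_x^b \partial_z^a P| \leq C(d,a) \, \ell^{-n-|a|-|b|}
    \quad \text{for } |b| \leq 1.
  \end{equation}

  Now $\Phi = \Phi_k \circ \Phi_{k+1,\infty}$. Writing
  $\Phi_k^{-1}(t,s) = (\Psi(t,s), s)$, we find, for $x = (y,s)$,
  \begin{equation}
    \label{eq:K}
    K_k(x,t) = P(x, \Psi(t,s)) \det D_t \Psi(t,s).
  \end{equation}
  Since $\Psi$ is $2$-Lipschitz, (B) follows.

  To prove (A), regard $w = \omega_{k,q}$ as an additional variable
  (there is none if $k = 0$). The proof of Lemma~\ref{lem:diffeo} uses
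  only that $w \in [-1,1]^n$. By part (B) of that lemma, applied to
  $\Phi_{k-1}$, and by the formula for $\varphi_k$, the map $(x,w)
  \mapsto (r_k^{-1} \Phi_k(r_k x), w)$ has bounded derivatives of
  every positive order, uniformly in $k$. Its differential has a
  bounded inverse, so the inverse map has bounded derivatives too.
  Differentiating \eqref{eq:K} and using \eqref{eq:P}, we obtain
  \[
  |\partial_w^c \partial_x^b \partial_t^a K_k| \leq C
  (r_k/\ell)^{n+|a|+|b|+|c|} \, r_k^{-n-|a|-|b|}
  \]
  for $|a| \leq 2n+3$ and $|b|, |c| \leq 1$. The exponent of
  $r_k/\ell = 2(k+1)^2/\varepsilon$ is at most $3n+5$, which gives
  (A).

  In (C), both functions are continuous densities of the same law.
\end{proof}

\begin{Empty}[Batches of signs]
  \label{e:batch}
  Fix $k \geq 1$ and the signs of generations less than $k$. A
  \emph{batch} consists of the signs $\sigma_{k,q,i}$ for which $i$ is
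  given and $q$ ranges over a given class modulo $2\Z^d$. The
  corresponding functions $\chi_{k,q}$ have disjoint supports. We
  number the batches by $m = 1, 2, \dots$ and put $\beta_m = |b_i|$,
  where $i$ is the index of the $m$-th batch. Then $\sum_m \beta_m =
  2^d n$.

  Let $K^{(m)}$ be the average of $K_k$ over all batches after the
  $m$-th. Thus $K^{(0)} = K_{k-1}$. For given $x$, the density
  $K_k(x,\cdot)$ involves only finitely many of the vectors
  $\omega_{k,q}$. Hence, by Proposition~\ref{prop:kernel}(A),
  $K^{(m)} \to K_k$ pointwise and boundedly as $m \to \infty$, for
  every choice of signs.
\end{Empty}

\begin{Proposition}
  \label{prop:batch}
  Fix the batches before the $m$-th, and denote by $\sigma_q$ the
  signs of the $m$-th batch. Then
  \[
  K^{(m)} - K^{(m-1)} = \sum_q \sigma_q H_q,
  \]
  where the functions $H_q(x,t)$ do not depend on these signs and
  satisfy
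  \begin{enumerate}
  \item[(A)] $|\partial_x^b \partial_t^a H_q| \leq C \beta_m \Lambda_k
    \, r_k^{-n-|a|-|b|}$ for $|a| \leq 2n+3$ and $|b| \leq 1$;
  \item[(B)] $H_q(x,t) = 0$ unless
    \[
    |s - r_k q_d| < r_k, \qquad |x - r_k q| \leq C r_k, \qquad |t -
    \widehat\Phi_{k-1}(r_k q)| \leq C r_k.
    \]
  \end{enumerate}
\end{Proposition}

\begin{proof}
  Fix the later batches for the moment. For every bounded continuous
  function $\zeta$ on $\R^n$,
  \begin{equation}
    \label{eq:push}
    \int K_k(x,t) \zeta(t) \diff t = \int P(x,z) \, \zeta \big(
    \widehat\Phi_{k-1}(\varphi_k(z,s)) \big) \diff z,
  \end{equation}
  with $P$ as in the preceding proof. For each $z$, the integrand
  depends on at most one of the signs $\sigma_q$, because the supports
  of the $\chi_{k,q}$ are disjoint. A function of one sign is affine.
  Hence $K_k(x,t)$ is an affine function of finitely many $\sigma_q$.
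  The coefficient of $\sigma_q$ is half the difference of the values
  at $\sigma_q = \pm 1$. Changing this sign moves $\omega_{k,q}$ by a
  vector of length $2\beta_m$, so the coefficient satisfies (A), by
  Proposition~\ref{prop:kernel}(A).

  Only the points $z$ with $|z - y| \leq r_k$ and $(z,s) \in \spt
  \chi_{k,q}$ contribute to this difference in \eqref{eq:push}. Their
  images under $\widehat\Phi_{k-1} \circ \varphi_k$ lie within $Cr_k$
  of $\widehat\Phi_{k-1}(r_k q)$. So the coefficient satisfies (B) as
  well.

  We let $H_q$ be its average over the later batches. Then $K^{(m)}$
  is affine in the $\sigma_q$, with coefficients $H_q$. Its constant
  term is its average over these signs, that is, $K^{(m-1)}$.
\end{proof}

\section{Main result}
\label{sec:main}

\begin{Theorem}
  \label{thm:main}
  Let $d \geq 2$, $0 < \gamma \leq 1$ and $0 < \delta \leq 1/4$. Let
  $f$ be a $\gamma$-fractional distribution on $\R^d$. There are
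  functions $u_1, \dots, u_{d-1} \in C^1(\R^d)$ and $v \in C(\R^d)$
  such that
  \[
  \diff u_1 \wedge \cdots \wedge \diff u_{d-1} \wedge \diff v = f
  \]
  and
  \begin{enumerate}
  \item[(A)] $\Phi = (u_1, \dots, u_{d-1}, x_d)$ is a $C^1$
    diffeomorphism of $\R^d$, with $\|\Phi - \id\|_\infty \leq \delta$
    and $\|D\Phi - I\|_\infty \leq \delta$;
  \item[(B)] whenever $x, x' \in \R^{d-1} \times [-S,S]$ and $0 < h =
    |x - x'| \leq 1$,
    \[
    |v(x) - v(x')| \leq C(d,\gamma,\delta) \, [f]_\gamma \, (1+S) \,
    h^\gamma \left( \log \frac{e}{h} \right)^{6d+7}.
    \]
  \end{enumerate}
\end{Theorem}

\begin{proof}
  We may assume that $[f]_\gamma \leq 1$. By Lemma~\ref{lem:change},
  it suffices to find $\Phi$ as in (A) and a function $V$ that
  satisfies \eqref{eq:straight} and the estimate in (B). That estimate
  passes to $v = V \circ \Phi$, because $\Phi$ is Lipschitz and
  preserves the last coordinate.

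  Suppose first that $f$ is a bounded function. No constant will
  depend on $\|f\|_\infty$. For a bounded interval $J$, put
  \[
  W_k(t,J) = \int_{\R^n \times J} f(x) K_k(x,t) \diff x.
  \]
  By Lemma~\ref{lem:slab} and Proposition~\ref{prop:kernel}, whatever
  the signs,
  \begin{equation}
    \label{eq:short}
    |\partial_t^a W_k(t,J)| \leq C \Lambda_k \, r_k^{-|a|} |J|^\gamma
    \quad \text{if } |J| \leq r_k \text{ and } |a| \leq 1.
  \end{equation}

  \emph{Choice of the signs.} Let $\mathcal{D}_k$ be the set of dyadic
  intervals $J$ with $r_k \leq |J| \leq 1$. Suppose that the
  generations before $k \geq 1$ have been fixed. We claim that
  generation $k$ can be chosen so that
  \begin{equation}
    \label{eq:long}
    |\partial_t^a (W_k - W_{k-1})(t,J)| \leq C (k+1) \Lambda_k \,
    r_k^{\gamma - |a|} \quad \text{if } J \in \mathcal{D}_k \text{ and
    } |a| \leq 1.
  \end{equation}
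  We choose the batches in order. Define $W^{(m)}$ as $W_k$, with
  $K^{(m)}$ in place of $K_k$. Once the batches before the $m$-th are
  fixed, Proposition~\ref{prop:batch} gives
  \[
  (W^{(m)} - W^{(m-1)})(t,J) = \sum_q \sigma_q Y_{q,J}(t), \qquad
  Y_{q,J}(t) = \int_{\R^n \times J} f(x) H_q(x,t) \diff x.
  \]
  Let us check the hypotheses of Proposition~\ref{prop:balance} for $J
  \in \mathcal{D}_k$. The function $Y_{q,J}$ is supported in a ball of
  radius $Cr_k$. Only the part of $J$ in $I_q = (r_k q_d - r_k, r_k
  q_d + r_k)$ matters, and it is the union of two intervals of length
  at most $r_k$. Hence Lemma~\ref{lem:slab} gives
  \[
  |\partial^a Y_{q,J}| \leq C \beta_m \Lambda_k \, r_k^{\gamma - |a|}
  \quad \text{for } |a| \leq 2n+3.
  \]
  The interval $I_q$ meets at most $2(k+1)$ members of
  $\mathcal{D}_k$. Finally, for fixed $J$ the supports are locally
  finite, because $\Phi_{k-1}$ moves points by less than $1$. We can
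  therefore choose the $m$-th batch so that
  \[
  |\partial_t^a (W^{(m)} - W^{(m-1)})(t,J)| \leq C \beta_m (k+1)
  \Lambda_k \, r_k^{\gamma - |a|}
  \]
  for all $J \in \mathcal{D}_k$ and $|a| \leq 1$. By
  Paragraph~\ref{e:batch}, the $\beta_m$ are summable, $W^{(0)} =
  W_{k-1}$, and $W^{(m)} \to W_k$ pointwise. This proves
  \eqref{eq:long}. Proceeding by induction on $k$, we fix all the
  signs, and with them the diffeomorphism $\Phi$. It satisfies (A) by
  Lemma~\ref{lem:diffeo}.

  \emph{The primitive.} Put $V_k(t,s) = W_k(t,[0,s])$ for $s \geq 0$
  and $V_k(t,s) = -W_k(t,[s,0])$ for $s < 0$. Let $U_0 = V_0$ and $U_k
  = V_k - V_{k-1}$ for $k \geq 1$. If $|s| \leq S$, the binary
  expansion of $|s|$ splits the interval between $0$ and $s$ into at
  most $S + k$ members of $\mathcal{D}_k$ and one interval of length
  less than $r_k$. By \eqref{eq:short} and \eqref{eq:long},
  \begin{equation}
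    \label{eq:Uk}
    |\partial_t^a U_k(t,s)| \leq C (1+S) (k+1)^2 \Lambda_k \,
    r_k^{\gamma - |a|} \quad \text{for } |a| \leq 1.
  \end{equation}
  For $k = 0$, only \eqref{eq:short} is needed. Thus $V = \sum_k U_k$
  converges uniformly on $\R^n \times [-S,S]$, and $V(t,0) = 0$.

  Consider two points of this slab at distance $h \leq 1$. We claim
  that the corresponding values of $U_k$ differ by at most
  \[
  C (1+S) (k+1)^2 \Lambda_k \min\{h, r_k\}^\gamma.
  \]
  If $h \geq r_k$, this follows from \eqref{eq:Uk} with $a = 0$. If $h
  < r_k$, we use \eqref{eq:Uk} and $r_k^{\gamma-1} h \leq h^\gamma$
  for the increment in $t$, and \eqref{eq:short} for the increment in
  $s$. Now
  \[
  \sum_{k \geq 0} (k+1)^{6n+12} \min\{h, 2^{-k}\}^\gamma \leq C
  h^\gamma \left( \log \frac{e}{h} \right)^{6n+13}
  \]
  and $6n + 13 = 6d + 7$. So $V$ satisfies the estimate in (B).

  Let $\zeta \in C_c^\infty(\R^d)$. An integration by parts in $s$ and
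  Fubini's theorem give
  \[
  - \int V_k \, \partial_s \zeta = \int f(x) \left( \int K_k(x,t) \,
  \zeta(t, x_d) \diff t \right) \diff x.
  \]
  Two choices of signs that agree up to generation $k$ yield
  diffeomorphisms within $Cr_k$ of each other. The probability density
  $K_k(x,\cdot)$ is therefore supported within $Cr_k$ of
  $\widehat\Phi(x)$. Hence the inner integral converges to
  $\zeta(\Phi(x))$ uniformly, with support in a fixed compact set.
  Letting $k \to \infty$, we obtain \eqref{eq:straight}.

  \emph{General data.} Let $f_j = f * \eta_j$, where $(\eta_j)$ is a
  sequence of even, nonnegative mollifiers. By \eqref{eq:frac}, each
  $f_j$ is a bounded function with $[f_j]_\gamma \leq 1$. Let $\Phi^j$
  and $V^j$ be the maps just constructed for $f_j$. By
  Lemma~\ref{lem:diffeo}(D) and the Arzel\`a--Ascoli theorem, along a
  subsequence, $\Phi^j \to \Phi$ locally in $C^1$ and $V^j \to V$
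  locally uniformly. The bounds pass to the limit, and in particular
  $\Phi$ is a diffeomorphism. For $\zeta \in C_c^\infty(\R^d)$, we
  have $\eta_j * (\zeta \circ \Phi^j) \to \zeta \circ \Phi$ in
  $W^{1,1}(\R^d)$. Hence
  \[
  - \int V \partial_s \zeta = \lim_{j} \, \langle f, \eta_j * (\zeta
  \circ \Phi^j) \rangle = \langle f, \zeta \circ \Phi \rangle.
  \qedhere
  \]
\end{proof}

\begin{Corollary}
  \label{cor:bounded}
  Every $f \in L^\infty(\R^d)$ is the Jacobian of a map $u \colon \R^d
  \to \R^d$ that has a modulus of continuity $C h \log(e/h)^{6d+7}$ on
  each compact set. In particular, $u$ is locally $\alpha$-H\"older
  for every $\alpha < 1$. If $f$ is bounded below by a positive
  constant, then $u$ can be taken to be a homeomorphism whose inverse
  has a modulus of the same form.
\end{Corollary}

\begin{proof}
  Apply Theorem~\ref{thm:main} with $\gamma = 1$, so that $u$ is the
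  composition of $\Phi$ with $(t,s) \mapsto (t, V(t,s))$. By
  \eqref{eq:straight}, $\partial_s V = (f / \det D\Phi) \circ
  \Phi^{-1}$. If $f$ is bounded below by a positive constant, then
  $\partial_s V \geq \lambda$ for some $\lambda > 0$. As $V$ is
  continuous, $u$ is a homeomorphism, and
  \[
  \lambda |s - s'| \leq |V(t,s) - V(t',s')| + |V(t',s') - V(t,s')|
  \]
  gives the modulus of its inverse.
\end{proof}

\begin{Empty}[Sharpness and scope]
  For $\gamma < 1$, Proposition~\ref{prop:lower} shows that the
  exponent $6d+7$ cannot be replaced by any number less than
  $(1-\gamma)/3$, even if the $u_i$ are only required to be Lipschitz.
  For $\gamma = 1$, it is proved in \cite{DK} that, for some $p = p(d)
  > 0$, there are positive continuous densities on the cube that are
  realized by no homeomorphism having, together with its inverse, a
  modulus $C h \log(e/h)^p$. By the proof of
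  Corollary~\ref{cor:bounded}, the exponent cannot be taken
  arbitrarily small in this case either. We have not determined its
  best value.

  Theorem~\ref{thm:main} prescribes no boundary values. Also, for
  $\gamma < 1$, it places all the roughness in one component. It does
  not provide a solution whose $d$ components share the exponent
  $(d-1+\gamma)/d$.
\end{Empty}

\end{document}
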